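\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[$L^p$ theory of three-body wave operators]{Wave operators and $L^p$ theory for the three-body problem}
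\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper determines the Lebesgue spaces on which the wave operators of three quantum particles in $\R^3$ are bounded. The masses are arbitrary and the pair potentials are Schwartz functions, with no smallness condition. We assume that no pair has a bound or half-bound state, and that zero is not a three-body eigenvalue. We show that the wave operators are bounded on $L^p(\R^6)$ for every $1<p<\infty$. In contrast with the two-body problem, they are unbounded on $L^1$ and on $L^\infty$ as soon as two of the pairs interact.

As in work of Ma, we treat each collision plane by a Fourier transform in the free variables and a two-body theory which is uniform through zero energy. The remaining multiple collisions gain a power of the distance to the origin in $L^2$, and we prove that they lose only a power of its logarithm in $L^1$ and $L^\infty$. We then invert the Faddeev equations in an algebra which interpolates between these two estimates.
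\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The three-body problem}
Consider three particles in $\R^3$ with finite positive masses. After removal of the center of mass, their configuration space is a Euclidean space $X\cong\R^6$. Each of the three pairs $\alpha$ determines an orthogonal splitting
\[
X=X_\alpha\oplus X^\alpha,\qquad x=(x_\alpha,x^\alpha),
\]
into free variables $x_\alpha\in\R^3$ and interaction variables $x^\alpha\in\R^3$. For $\alpha\ne\beta$, these Jacobi coordinates are related by
\begin{equation}\label{jacobi}
x_\beta=c\,x_\alpha+s\,x^\alpha,\qquad x^\beta=\pm(c\,x^\alpha-s\,x_\alpha),\qquad c^2+s^2=1,\quad cs\neq0,
\end{equation}
with scalars $c,s$ depending on $\alpha,\beta$ and the masses. In particular, $(x^\alpha,x^\beta)$ and $(x_\alpha,x_\beta)$ are both linear coordinates on $X$.

Let $V_\alpha\in\cS(X^\alpha)$ be real valued, and put
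\[
H_0=-\Delta,\qquad H_\alpha=H_0+V_\alpha(x^\alpha),\qquad H=H_0+V,\qquad V=\sum_\alpha V_\alpha(x^\alpha).
\]
We write $h_\alpha=-\Delta+V_\alpha$ for the subsystem operator on $L^2(X^\alpha)$. Our hypotheses are the following.
\begin{itemize}
\item[(A1)] No $h_\alpha$ has an eigenvalue or a half-bound state, the latter being a nonzero solution of $h_\alpha v=0$ with $v=O(|x^\alpha|^{-1})$.
\item[(A2)] Zero is not an eigenvalue of $H$.
\end{itemize}
By Hardy's inequality, both hold if the negative parts of the $V_\alpha$ are small, however large the positive parts may be. Negative eigenvalues of $H$ are allowed.

The wave operators are the strong limits
\[
W_\pm=\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}.
\]
Under (A1) they are unitary maps from $L^2(X)$ onto the continuous subspace of $H$; see \cite{Fa,PSS,SS}. We will prove the following.

\begin{maintheorem}\label{T1}
Assume (A1) and (A2). Then $W_\pm$ and $W_\pm^*$ extend to bounded operators on $L^p(\R^6)$ for every $1<p<\infty$.
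\end{maintheorem}

The range of $p$ is sharp, as we state in \S\ref{s:statements}.

\subsection{Review of the two-body problem}
For a decaying potential on $\R^n$, $n\ge3$, Yajima \cite{Y1} proved that the wave operators are bounded on $L^p$ for all $1\le p\le\infty$ when zero energy is regular. Since they intertwine $H_0$ with $H$, this one statement transfers the $L^p$ estimates for all functions of the Laplacian to the perturbed operator. It has been extended in many directions. We mention the low-dimensional results \cite{We,Y2}, the structure formulas of Beceanu \cite{Be} and Beceanu--Schlag \cite{BS}, and the recent study of endpoints by Cheng--Miao--Yao \cite{CMY}.

The starting point of \cite{Y1} is that the first Born term of a potential is an average of reflections, each followed by multiplication by the indicator function of a half-space. The averaging measure is finite if the potential decays. In three dimensions, the whole wave operator has a similar form \cite{Be,BS}.

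For three particles the $L^2$ theory goes back to Faddeev \cite{Fa}, Iorio--O'Carroll \cite{IO} and Ginibre--Moulin \cite{GM}. The asymptotics of distorted plane waves were studied by Hassell \cite{Ha}, and Hong \cite{Ho} proved Strichartz estimates for small interactions. However, we know of no earlier $L^p$ bound for three-body wave operators with $p\neq2$, even for small potentials, except when the variables separate.

\subsection{Motivating the argument}
Two difficulties appear with several collision planes $X_\alpha$.

The first is that a fixed total energy $E$ does not fix the energy of a subsystem. After a Fourier transform in $x_\alpha$, the operator $h_\alpha$ is probed at the energies $E-|\xi_\alpha|^2$, which pass through its threshold. The same difficulty arises in Ma's Fredholm theory \cite{Ma}. In that work, Vasy's two-body estimates \cite{Va}, which are uniform down to zero energy, are inserted as a black box through Plancherel's theorem in the free variables. What is left of the three-body problem is an error with better decay. Hypothesis (A1) is the spectral hypothesis of \cite{Ma}, and we use it in the same way. We do not need the pseudodifferential calculus of \cite{Ma}, but we need two black boxes: a uniform resolvent bound, and a form of the two-body structure formula. With them, the problem is reduced to inverting $I+K$, where the Faddeev operator $K$ describes a passage from one collision plane to another. In $L^2$, the part of $K$ which ends at distance $R$ from the origin has norm $O(R^{-\delta})$.

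The second difficulty has no counterpart in $L^2$. The half-space produced by one collision multiplies the potential of the next, so that one has to scatter off half of a collision plane. The Born term of such a potential is a singular integral of reflections, and the two-body iteration breaks down. We will not analyze these singular integrals. We show instead that, within distance $R$ of the origin, a collision plane cut by a bounded number of half-spaces gives an average of reflections of total mass $O(\log^3R)$, wherever the cuts are. A power gain in $L^2$ and a logarithmic loss in $L^1$ and $L^\infty$ interpolate to a gain in every $L^p$, $1<p<\infty$.

\subsection{Statements of further results}\label{s:statements}
The loss just described cannot be avoided.

\begin{maintheorem}\label{T2}
Assume (A1) and (A2), and let $p=1$ or $p=\infty$. Then an estimate $\|W_\pm f\|_{L^p}\le C\|f\|_{L^p}$, $f\in\cS(X)$, holds if and only if at most one of the potentials $V_\alpha$ is nonzero.
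\end{maintheorem}

Let $P_c$ be the projection onto the continuous subspace of $H$. For a bounded Borel function $F$ we have $F(H)P_c=W_\pm F(H_0)W_\pm^*$ and $F(H_0)=W_\pm^*F(H)P_cW_\pm$. Theorem \ref{T1} therefore gives the following.

\begin{corollary}
Assume (A1) and (A2), and let $1<p,q<\infty$. There is a constant $C$, independent of $F$, such that
\[
C^{-1}\|F(H_0)\|_{L^p\to L^q}\le\|F(H)P_c\|_{L^p\to L^q}\le C\|F(H_0)\|_{L^p\to L^q}.
\]
\end{corollary}

For example, in this range the Bochner--Riesz means, the spectral projections and the wave propagator of $HP_c$ obey exactly the same $L^p$ estimates as those of the Laplacian on $\R^6$.

\subsection{Summary of main innovations and future directions}
The new ingredients are:
\begin{itemize}
\item the estimate with logarithmic loss for a truncated collision plane (\S\ref{s:log});
\item the inversion of the Faddeev operator in an interpolation algebra, which is what allows large potentials (\S\ref{s:inv});
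\item the obstruction at $p=1,\infty$, which we derive from the classical pole of the double scattering amplitude (\S\ref{s:end}).
\end{itemize}
Trading an $L^2$ gain against a weak loss is a standard device for rough singular integrals \cite{DR}. Wiener's lemma was used to treat large two-body potentials in \cite{BG,Be,BS}.

We do not treat four or more particles, subsystems with bound or half-bound states, or singular pair potentials.

\section{Two-body preliminaries}\label{s:two}
In this section, we will set up the two-body statements which are used later as black boxes. They are essentially known. We give a proof of the second one, since we need it in a particular form.

We write $D=-i\nabla$, $e_\eta(x)=e^{i\eta\cdot x}$ and $\tau_yf=f(\cdot+y)$. Inner products are linear in the second slot, and $\|\cdot\|$ is the $L^2$ norm or the $L^2$ operator norm. Since $W_+$ is the complex conjugate of $W_-$, we only consider $W=W_-$. We let $W_\alpha$ be the corresponding wave operator of $H_\alpha$.

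\subsection{Uniform resolvent estimates}
Let $w(u)=\la u\ra^{-4}$ on $\R^3$, and let $r(k)$ be either $r_0(k)=(-\Delta-k^2)^{-1}$ or $r_\alpha(k)=(h_\alpha-k^2)^{-1}$. Under (A1), the operator $w\,r(k)\,w$ extends to a $C^2$ function of $k$ in the closed half-plane $\im k\ge0$, and
\begin{equation}\label{JK}
\|\partial_k^j\,w\,r(k)\,w\|\le C\la k\ra^{-1},\qquad j=0,1,2.
\end{equation}
See \cite{JK}. For $r_0$ this follows from the kernel $e^{ik|u-u'|}/4\pi|u-u'|$ and the usual high energy bounds, and for $r_\alpha$ from $r_\alpha=(1+r_0V_\alpha)^{-1}r_0$. The point is that \eqref{JK} holds through $k=0$.

\subsection{Truncated isometries}
Euclidean isometries $g$ of $\R^n$ act on functions by composition. They commute with $H_0$.

\begin{definition}
Consider the operators $1_Pg$, where $P$ is an intersection of at most $k$ affine half-spaces. Their absolutely convex hull, closed in the weak operator topology of $L^2(\R^n)$, is the unit ball of a normed space, which we denote by $\cM_k$.
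\end{definition}

Since $g\,1_P=1_{P'}g$ with $P'$ congruent to $P$, the space $\cM_k$ is closed under adjoints, and $\cM_j\cM_k\subset\cM_{j+k}$ with submultiplicative norms. The triangle inequality holds for weak integrals in $\cM_k$. Finally,
\begin{equation}\label{MLp}
\|Mf\|_{L^p}\le\|M\|_{\cM_k}\|f\|_{L^p},\qquad f\in L^2\cap L^p,\quad 1\le p\le\infty.
\end{equation}

\subsection{The first Born term}
For a function or an operator $U$ on $\R^n$, we set
\[
\Gamma(U)f=i\int_0^\infty e^{-itH_0}Ue^{itH_0}f\,dt,\qquad f\in\cS(\R^n),
\]
whenever the improper integral converges in the sense of distributions. In this section, Fourier transforms are normalized by $\Theta(v)=\int\hat\Theta(\kappa)e^{i\kappa\cdot v}d\kappa$. The next lemma is Yajima's formula \cite{Y1}, with a linear change of variables built in.

\begin{lemma}\label{l:born}
Let $U(x)=\Theta(Lx+b)$, where $\Theta\in\cS(\R^m)$, $b\in\R^m$, and $L:\R^n\to\R^m$ is linear of rank at least $3$. For $\omega\in\Sp^{m-1}$, put
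\[
a=|L^T\omega|,\qquad \nu=L^T\omega/a,\qquad \ell(\omega,\sigma)=\int_0^\infty\hat\Theta(s\omega)s^{m-2}e^{is\sigma}ds.
\]
Then
\begin{gather}
\Gamma(U)f(x)=i\int_{\Sp^{m-1}}\int_0^\infty a^{-1}\ell\big(\omega,\omega\cdot b+a(\nu\cdot x-\lambda)\big)f(x-2\lambda\nu)\,d\lambda\,d\omega,\label{born}\\
\|\Gamma(U)\|_{\cM_1}\le\int_{\Sp^{m-1}}a^{-2}\|\ell(\omega,\cdot)\|_{L^1(\R)}\,d\omega.\label{bornnorm}
\end{gather}
\end{lemma}
\begin{proof}
We have $e^{-itH_0}e_\zeta e^{itH_0}f(x)=e^{i\zeta\cdot x-it|\zeta|^2}f(x-2t\zeta)$. Take $\zeta=L^T\kappa$, multiply by $\hat\Theta(\kappa)e^{i\kappa\cdot b}$, and integrate in $\kappa$ and $t$. The integral converges absolutely and uniformly in $x$, because
\[
\int_0^\infty|f(x-2t\zeta)|\,dt\le C_f|\zeta|^{-1}
\]
and $|L^T\kappa|^{-1}$ is locally integrable. The substitution $\kappa=s\omega$, $t=\lambda/(sa)$ gives \eqref{born}.

Now put $\sigma=\nu\cdot x-\lambda$. Then $x-2\lambda\nu$ is the reflection of $x$ in the hyperplane $\{x':\nu\cdot x'=\sigma\}$, and $\lambda>0$ means that $x$ lies in the half-space $\nu\cdot x>\sigma$. Thus \eqref{born} is an integral of truncated reflections against $a^{-1}\ell(\omega,\omega\cdot b+a\sigma)\,d\sigma\,d\omega$. This proves \eqref{bornnorm}.
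\end{proof}

\subsection{The two-body wave operator}
The following is a version of the structure formula of \cite{Y1,Be,BS}.

\begin{proposition}\label{p:two}
Under (A1), the operator $W_\alpha$ is unitary and belongs to $\cM_1$.
\end{proposition}
\begin{proof}
We have $W_\alpha=I\otimes W^\alpha$, where $W^\alpha$ is the wave operator of $h_\alpha$. It is unitary by (A1) and two-body asymptotic completeness. So we work on $\R^3$, with variable $u$.

Take $L=I$ in Lemma \ref{l:born}. By the Cauchy--Schwarz inequality, Plancherel's theorem in $\sigma$, and Hardy's inequality,
\begin{equation}\label{yaj}
\|\Gamma(U)\|_{\cM_1}\le C\|\la\sigma\ra\ell\|_{L^2(\Sp^2\times\R)}\le C\big(\|\hat U\|_{H^1}+\||\kappa|^{-1}\hat U\|\big)\le C\|\la u\ra U\|.
\end{equation}
This extends from Schwartz functions to all $U$ with $\la u\ra U\in L^2$, since $\|e^{itH_0}f\|_{L^\infty}\le C_f\la t\ra^{-3/2}$.

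Let $\mathcal Y$ be the class of operators $\int U_y\tau_y\,d\mu(y)$ with $\int\|\la u\ra U_y\|\,d|\mu|(y)<\infty$. Translations commute with $H_0$, so \eqref{yaj} shows that $\Gamma$ maps $\mathcal Y$ to $\cM_1$. Duhamel's formula gives $W^\alpha=I-\Gamma(V_\alpha W^\alpha)$. Hence it suffices to show that $V_\alpha W^\alpha\in\mathcal Y$.

The stationary formula $W^\alpha f=f-\int r_\alpha(|\eta|)V_\alpha e_\eta\,\hat f(\eta)\,d\eta$ and the resolvent identity give
\begin{gather*}
V_\alpha W^\alpha f=V_\alpha f-V_\alpha\Gamma(V_\alpha)f+\int q(\cdot,\eta)\,e_\eta\hat f(\eta)\,d\eta,\\
q(\cdot,\eta)=e_{-\eta}V_\alpha r_0(|\eta|)V_\alpha r_\alpha(|\eta|)V_\alpha e_\eta .
\end{gather*}
The first term is in $\mathcal Y$. For the second, apply \eqref{born} to $U=V_\alpha$. Two integrations by parts give $\ell(\nu,\sigma)=O(\la\sigma\ra^{-2})$. Therefore
\[
\|\la u\ra V_\alpha(u)\,\ell(\nu,\nu\cdot u-\lambda)\|_{L^2_u}\le C\la\lambda\ra^{-2},
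\]
and the second term is in $\mathcal Y$. For the third, \eqref{JK} gives
\[
\|\la u\ra\partial_\eta^\kappa q(\cdot,\eta)\|\le C\la\eta\ra^{-2}(1+|\eta|^{-1}),\qquad|\kappa|\le2,
\]
and $q$ is Lipschitz at $\eta=0$. Thus $\la u\ra q\in H^2(\R^3_\eta;L^2_u)$. As $\la y\ra^{-2}\in L^2(\R^3)$, it follows that $q(\cdot,\eta)=\int U_y\,e^{iy\cdot\eta}dy$ with $\int\|\la u\ra U_y\|\,dy<\infty$. The third term equals $\int U_y\tau_yf\,dy$, so it is in $\mathcal Y$ too.
\end{proof}

\section{Decay estimate for the Faddeev operator}\label{s:L2}
In this section, we will develop the $L^2$ theory. The framework is that of \cite{Fa,IO,GM}. What we need in addition is a power rate of decay in space which is uniform in the energy.

\subsection{Inserting the two-body estimate}
Let $w_\alpha=\la x^\alpha\ra^{-4}$, and let $R_0(z)$, $R_\alpha(z)$, $R(z)$ be the resolvents of $H_0$, $H_\alpha$, $H$. Write $\cH_\alpha$ for the space with norm $\|w_\alpha v\|$, and $\cH=\bigoplus_\alpha\cH_\alpha$.

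\begin{lemma}\label{l:unif}
For all $\beta,\gamma$, we have
\begin{equation}\label{IO}
\|w_\gamma e^{-itH_0}w_\beta\|\le C\la t\ra^{-3/2}.
\end{equation}
The operators $w_\gamma R_0(z)w_\beta$ and $w_\gamma R_\beta(z)w_\beta$ extend to bounded, uniformly $\frac12$-H\"older continuous functions on $\im z\ge0$.
\end{lemma}
\begin{proof}
The free evolution in $x_\beta$ is unitary and commutes with $w_\beta$. The free evolution in $x^\beta$, composed with $w_\beta$, maps $L^2$ to $L^2_{x_\beta}L^\infty_{x^\beta}$ with norm $O(|t|^{-3/2})$. By \eqref{jacobi}, $w_\gamma\in L^\infty_{x_\beta}L^2_{x^\beta}$. This proves \eqref{IO}, and the claim on $R_0$ follows by integration in $t$.

After a Fourier transform in $x_\beta$, the operator $R_\beta(z)$ acts in each fiber as $r_\beta(k)$, with $k=(z-|\xi_\beta|^2)^{1/2}$ in the closed first quadrant. So Plancherel's theorem and \eqref{JK} prove the claim for $w_\beta R_\beta w_\beta$. The general case follows from $R_\beta=R_0-R_0V_\beta R_\beta$.
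\end{proof}

For real $E$, we write $R_0(E)$ and $R_\beta(E)$ for the boundary values from above. We define
\[
T_\beta(E)=V_\beta-V_\beta R_\beta(E)V_\beta:\cH_\beta\to w_\beta L^2,
\]
so that $R_\beta V_\beta=R_0T_\beta$. The \emph{Faddeev operator} on $\cH$ is
\[
(K(E)Q)_\gamma=\sum_{\beta\neq\gamma}R_\beta(E)V_\beta Q_\beta=\sum_{\beta\ne\gamma}R_0(E)T_\beta(E)Q_\beta .
\]
It is bounded and norm continuous in $E$.

\subsection{The decay estimate}
\begin{proposition}\label{p:decay}
Let $\delta=1/12$. For $E\ge0$ and $R\geq1$, the operator $K(E)$ is compact, and
\begin{equation}\label{decay}
\|K(E)\|_{\cH\to\cH}\le C\la E\ra^{-\delta},\qquad\|1_{\{|x|>R\}}K(E)\|_{\cH\to\cH}\le CR^{-\delta}.
\end{equation}
\end{proposition}
\begin{proof}
It suffices to prove the two bounds for $w_\gamma R_0(E)w_\beta$ on $L^2$, where $\gamma\ne\beta$. Fix $\vartheta\in C_c^\infty(\R)$ equal to $1$ near $0$. For $T\ge1$, set
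\[
m_T(\sigma)=i\int_0^\infty e^{-it\sigma}\vartheta(t/T)\,dt .
\]
Then $|m_T|\le CT\la\sigma\ra^{-1}$ and $|m_T'|\le CT^2\la\sigma\ra^{-2}$. By \eqref{IO},
\begin{equation}\label{tail}
\|w_\gamma(R_0(E)-m_T(H_0-E))w_\beta\|\le CT^{-1/2}.
\end{equation}

Let $E\ge1$. Split momentum space into six cones, on each of which one of the six components of $(\xi^\beta,\xi^\gamma)$ is at least $c_0|\xi|$ in size. Let $\Sigma$ be one of them. Call the large component $\xi_1$, the dual variable $x_1$, and the orthogonal momenta $\xi'$. One of $w_\beta,w_\gamma$ is bounded by $\la x_1\ra^{-1}$. Hence the contribution of $\Sigma$ to $w_\gamma m_T(H_0-E)w_\beta$ has norm at most
\[
CT\sup_{\xi'}\Big(\int1_\Sigma\,\la|\xi|^2-E\ra^{-2}d\xi_1\Big)^{1/2}\le CTE^{-1/4}.
\]
Here the integrand is $O(E^{-2})$ where $|\xi|^2\le E/2$, and elsewhere $|\xi_1|\ge c_0\sqrt{E/2}$, so that $|\xi|^2$ can be used as the variable of integration. Choosing $T=E^{1/6}$ gives the first bound.

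For the second bound we may now assume $E\le R$. We use $|x|\le C(|x^\gamma|+|x^\beta|)$. The factor $x^\gamma$ is absorbed by $w_\gamma$. The factor $x^\beta$ is commuted through $m_T(H_0-E)$ and absorbed by $w_\beta$. The commutator has norm at most $\sup_\xi2|\xi||m_T'(|\xi|^2-E)|$. Thus
\[
\||x|\,w_\gamma m_T(H_0-E)w_\beta\|\le CT^2\la E\ra^{1/2}.
\]
With \eqref{tail} we obtain the bound $C(T^{-1/2}+T^2R^{-1/2})$, and we choose $T=R^{1/5}$.

Finally, $K(E)$ maps $\cH$ boundedly into $H^2_{\rm loc}$ by elliptic regularity. Compactness follows from Rellich's theorem and the second bound.
\end{proof}

\subsection{Invertibility at each energy}
We will use the limiting absorption principle \cite{Mo,PSS}, together with the absence of positive eigenvalues and thresholds \cite{FH}. They imply that $\la\varphi,R(E\pm i\epsilon)\varphi\ra$ is bounded as $\epsilon\downarrow0$, for $E>0$ and $\varphi\in C_c^\infty(X)$. Consequently
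\begin{equation}\label{LAP}
\|R(E-i\epsilon)\varphi\|=O(\epsilon^{-1/2}).
\end{equation}

\begin{proposition}\label{p:inv}
The operator $I+K(E)$ is invertible on $\cH$ for every $E\ge0$.
\end{proposition}
\begin{proof}
By compactness, it is enough to show that $Q+K(E)Q=0$ implies $Q=0$. Put $\psi_\beta=-R_\beta(E)V_\beta Q_\beta$ and $\psi=\sum_\beta\psi_\beta$. These functions lie in every $\cH_\gamma$, and $Q_\beta+\psi_\beta=\psi$. Hence $T_\beta Q_\beta=V_\beta\psi$, and
\[
\psi_\beta=-R_0(E)V_\beta\psi,\qquad (H-E)\psi=0 .
\]
So we only have to show that $\psi=0$.

Suppose first that $E>0$. We claim that, for $v\in L^2$ and all $\beta,\gamma$,
\begin{equation}\label{littleo}
\|w_\gamma(R_0(E+i\epsilon)-R_0(E))w_\beta v\|=o(\epsilon^{1/2}).
\end{equation}
By Lemma \ref{l:unif}, it suffices to check this for $v\in C_c^\infty$. The kernel of $R_0(k^2)$ is a constant multiple of $k^2|x|^{-2}H^{(1)}_2(k|x|)$. Therefore
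\[
|(R_0(E+i\epsilon)-R_0(E))w_\beta v|\le C\min(1,\epsilon\la x\ra)\la x\ra^{-5/2}\le C\epsilon^{3/4}\la x\ra^{-7/4}.
\]
Since $w_\gamma\la x\ra^{-7/4}\in L^2(X)$, this proves \eqref{littleo}.

Now let $\psi^\epsilon=-R_0(E+i\epsilon)V\psi\in H^2(X)$. Then $(H-E-i\epsilon)\psi^\epsilon=V(\psi^\epsilon-\psi)$, and the right side is $o(\epsilon^{1/2})$ in $L^2$ by \eqref{littleo}. With \eqref{LAP}, we get $\la\varphi,\psi\ra=\lim\la\varphi,\psi^\epsilon\ra=0$ for all $\varphi\in C_c^\infty$.

Suppose next that $E=0$. By (A2), it suffices to show that $\psi\in L^2$. The kernel of $R_0(0)$ is a multiple of $|x-x'|^{-4}$, and for $\gamma\neq\beta$,
\[
\la x\ra^{1/2}\le C\big(\la x^\gamma\ra^{1/2}+\la x'^\beta\ra^{1/2}+|x-x'|^{1/2}\big).
\]
The kernel of $|D|^{-5/2}$ is a multiple of $|x-x'|^{-7/2}$. By the fractional Hardy inequality in $X^\alpha$, the operator $\la x^\alpha\ra^{-2}|D|^{-r}$ is bounded for $r=1$ and $r=5/4$. It follows that $\la x\ra^{1/2}w_\gamma R_0(0)w_\beta$ is bounded. Since $Q=-K(0)Q$, we conclude that $\la x\ra^{1/2}w_\beta Q_\beta\in L^2$ for each $\beta$.

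For $\kappa>0$, the estimate \eqref{JK} gives
\[
\|(h_\beta+\kappa^2)^{-1}w\|^2=(2\kappa)^{-1}\|\partial_\kappa\, w\,r_\beta(i\kappa)\,w\|\le C\kappa^{-1}.
\]
Plancherel's theorem and the fractional Hardy inequality in $X_\beta$ now yield
\[
\|\psi_\beta\|\le C\||D_{x_\beta}|^{-1/2}w_\beta Q_\beta\|\le C\||x_\beta|^{1/2}w_\beta Q_\beta\|<\infty.\qedhere
\]
\end{proof}

Together with \eqref{decay}, this shows that $(I+K(E))^{-1}$ is bounded and continuous on $[0,\infty)$.

\subsection{A formula for the wave operator}
By Lemma \ref{l:unif} and Kato's theory of smooth operators \cite{Ka},
\begin{equation}\label{kato}
\|w_\beta e^{-itH_0}f\|_{L^2(\R\times X)}+\|w_\beta e^{-itH_\beta}f\|_{L^2(\R\times X)}\le C\|f\|.
\end{equation}
By duality, if $w_\beta^{-1}F\in L^2(\R\times X)$, then
\[
\cR_\beta F(t)=i\int_{-\infty}^te^{-i(t-s)H_\beta}F(s)\,ds
\]
is bounded and continuous with values in $L^2(X)$, and tends to $0$ as $t\to-\infty$.

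We let functions of $E$ act on $L^2(\R;\cH)$ as multipliers for the transform $\int e^{itE}F(t)\,dt$. Inserting a factor $e^{-\epsilon(t-s)}$ and using Lemma \ref{l:unif}, we see that $\cR_\beta$ is the multiplier $R_\beta(E)$. Define bounded maps
\begin{align*}
\Phi^0&:L^2(X)\to L^2(\R;\cH),&(\Phi^0f)_\beta(t)&=e^{-itH_0}f,\\
\Omega&:L^2(\R;\cH)\to L^2(X),&\Omega Q&=\sum_\beta(\cR_\beta V_\beta Q_\beta)(0).
\end{align*}
The transform of $\Phi^0f$ is supported in $E\geq0$.

\begin{proposition}\label{p:formula}
We have
\begin{equation}\label{formula}
W=I+\sum_\beta(W_\beta-I)+\Omega(I+K)^{-1}K\Phi^0 .
\end{equation}
\end{proposition}
\begin{proof}
Let $Q=(I+K)^{-1}\Phi^0f$, and put
\[
\psi_\beta=-\cR_\beta V_\beta Q_\beta,\qquad\psi=e^{-itH_0}f+\sum_\beta\psi_\beta .
\]
The equation for $Q$ says that $Q_\beta+\psi_\beta=\psi$. Hence $(i\partial_t-H_0)\psi_\beta=V_\beta\psi$, and $i\partial_t\psi=H\psi$. Since $\psi(t)-e^{-itH_0}f\to0$ as $t\to-\infty$, we get $Wf=\psi(0)=f-\Omega Q$. It remains to insert $(I+K)^{-1}=I-(I+K)^{-1}K$ and $\Omega\Phi^0=\sum_\beta(I-W_\beta)$.
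\end{proof}

\section{Estimate with logarithmic loss}\label{s:log}
In this section, we will estimate a collision with a bounded piece of a collision plane, in the norm of $\cM_2$.

A \emph{bump of scale} $R\ge2$ is a function $\rho\in C_c^\infty(X)$, supported in $|x|\le R$, with $|\partial^\kappa\rho|\le R^{-|\kappa|}$ for $|\kappa|\le12$. If $|U|\le Cw_\beta^2$, then by \eqref{kato} both $\Gamma(U)$ and
\[
\Gamma_\beta(U)=i\int_0^\infty e^{-itH_\beta}Ue^{itH_0}dt
\]
are bounded on $L^2$. Note that $\cR_\beta(Ue^{-itH_0}f)=\Gamma_\beta(U)e^{-itH_0}f$.

We also record that
\begin{equation}\label{Mkato}
\|w_\beta Me^{-itH_0}f\|_{L^2(\R\times X)}\le C\|M\|_{\cM_k}\|f\|,
\end{equation}
and that the function on the left depends weakly continuously on $M$ in the unit ball of $\cM_k$. Indeed, \eqref{Mkato} holds for $M=1_Pg$ by \eqref{kato}, hence on the convex hull, and then on its closure by weak lower semicontinuity. Continuity follows by testing against functions in $C_c(\R;L^2)$.

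\begin{proposition}\label{p:log}
Let $\rho$ be a bump of scale $R$, and let $P$ be an intersection of at most two half-spaces. Then
\[
\|\Gamma_\beta(V_\beta\rho1_P)\|_{\cM_2}\le C\log^3R,
\]
where $C$ is independent of $\rho$, $R$ and $P$.
\end{proposition}

The number of half-spaces is the same in the hypothesis and in the conclusion, which is what will allow us to iterate. We first prove the proposition assuming the following lemma.

\begin{lemma}\label{l:log}
Let $\rho$ be a bump of scale $R$, and let $P$ be an intersection of at most three half-spaces. Then $\|\Gamma(V_\beta\rho1_P)\|_{\cM_1}\le C\log^3R$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:log} assuming Lemma \ref{l:log}]
Let $U=V_\beta\rho1_P$. Since $e^{-itH_\beta}=W_\beta e^{-itH_0}W_\beta^*$, we have
\[
\Gamma_\beta(U)=W_\beta\,\Gamma(W_\beta^*U).
\]
If $M=g1_{P'}$ with $P'$ a half-space or $X$, then $\Gamma(MU)=g\,\Gamma(V_\beta\rho1_{P\cap P'})$. By the lemma, this has $\cM_1$ norm $O(\log^3R)$. By \eqref{Mkato} applied to $M^*$, the map $M\mapsto\Gamma(MU)$ is weakly continuous on the unit ball of $\cM_1$, so the bound holds on the whole ball. We now apply Proposition \ref{p:two} twice, once to $M=W_\beta^*$ and once to the outer factor $W_\beta$.
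\end{proof}

\begin{proof}[Proof of Lemma \ref{l:log}]
Write $P=\bigcap_{i\le k}\{\nu_i\cdot x>\sigma_i\}$ with $|\nu_i|=1$ and $k\le3$. If the boundary of one of these half-spaces misses the ball $|x|\le R$, then that half-space can be dropped, or else $\rho1_P=0$. So we may assume that $|\nu_i\cdot x-\sigma_i|\le2R$ on the ball.

Choose $0\le\varphi\in C_c^\infty((1/2,2))$ with $\sum_{j\in\mathbb Z}\varphi(2^{-j}r)=1$ for $r>0$. Then
\[
V_\beta\rho1_P=\sum_{\mathbf j}U_{\mathbf j},\qquad U_{\mathbf j}=V_\beta\,\rho\prod_{i\le k}\varphi\big(2^{-j_i}(\nu_i\cdot x-\sigma_i)\big),
\]
where the sum is over $\mathbf j\in\mathbb Z^k$ with $2^{j_i}<4R$ for all $i$. By \eqref{kato} and dominated convergence, $\sum_{\mathbf j}\Gamma(U_{\mathbf j})$ converges weakly to $\Gamma(V_\beta\rho1_P)$.

Each $U_{\mathbf j}$ has the form $\Theta(Lx+b)$ of Lemma \ref{l:born}, with $m=9+k\le12$ and
\[
\Theta(u,y,r)=V_\beta(u)\,\rho(Ry)\prod_i\varphi(r_i),\qquad Lx=\big(x^\beta,\;x/R,\;(2^{-j_i}\nu_i\cdot x)_i\big).
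\]
The profile $\Theta$ satisfies $|\hat\Theta|+|\nabla\hat\Theta|\le C\la\kappa\ra^{-12}$, uniformly in $\rho$ and $R$. Therefore
\[
\|\ell(\omega,\cdot)\|_{L^1}\le C\|1_{\{s>0\}}s^{m-2}\hat\Theta(s\omega)\|_{H^1(\R_s)}\le C .
\]

Since $|Lx|\ge|x^\beta|$, the map $L$ has three singular values which are at least $1$. The largest is at least $\Lambda=\max(1,\max_i2^{-j_i})$. In suitable orthonormal coordinates on $\R^m$, we thus have
\[
|L^T\omega|^2\ge\Lambda^2\omega_1^2+\omega_2^2+\omega_3^2\ge(\Lambda|\omega_1|)^{1/2}(\omega_1^2+\omega_2^2+\omega_3^2)^{3/4}.
\]
The function $|\omega_1|^{-1/2}(\omega_1^2+\omega_2^2+\omega_3^2)^{-3/4}$ is integrable on $\Sp^{m-1}$. By \eqref{bornnorm},
\[
\|\Gamma(U_{\mathbf j})\|_{\cM_1}\le C\Lambda^{-1/2}\le C\prod_{i\le k}\min(1,2^{j_i/6}).
\]
The sum of the right side over $\mathbf j$ is $O(\log^kR)$.
\end{proof}

\section{Inversion of the Faddeev operator}\label{s:inv}
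In this section, we will combine the estimates of \S\ref{s:L2} and \S\ref{s:log}, and show that $(I+K)^{-1}$ inherits the combined estimate.

\subsection{Fields and their two norms}
A \emph{field} is a bounded operator $\Phi:L^2(X)\to L^2(\R;\cH)$ such that
\[
\Phi e^{-isH_0}f=(\Phi f)(\cdot+s)\qquad\text{for all }s\in\R .
\]
We denote its operator norm by $\|\Phi\|_{(0)}$. A bounded scalar function $\mu(E)$ acts on fields by $\mu\Phi=\Phi\mu(H_0)$.

A field is \emph{elementary} if it has only one nonzero component, and this component is
\[
f\mapsto(\log R)^{-3}\rho\,1_P\,g\,e^{-itH_0}f .
\]
Here $\rho$ is a bump of some scale $R$, $P$ is an intersection of at most two half-spaces, and $g$ is an isometry. By \eqref{kato}, the elementary fields form a bounded set. We let $\|\Phi\|_{(1)}\in[0,\infty]$ be the norm whose unit ball is their absolutely convex hull, closed in the weak operator topology. This norm is invariant under $\Phi\mapsto\Phi g$. To bound a weakly continuous linear map of fields with respect to it, it suffices to test the map on elementary fields.

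\begin{lemma}\label{l:fields}
Let $\rho$ be a bump of scale $R$.
\begin{enumerate}
\item If the components of $\Phi$ are $M_\gamma e^{-itH_0}$ with $M_\gamma\in\cM_2$, then
\[
\|\rho\Phi\|_{(1)}\le\log^3R\sum_\gamma\|M_\gamma\|_{\cM_2}.
\]
\item If $\Phi$ is elementary or $\Phi=\Phi^0$, then $K\Phi$ has the form in (1), with $\|M_\gamma\|_{\cM_2}\le C$.
\item For every field, $\|\Omega\Phi\|_{L^2\to L^2}\le C\|\Phi\|_{(0)}$ and $\|\Omega\Phi\|_{\cM_2}\le C\|\Phi\|_{(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds for $M_\gamma=1_Pg$ by definition, and extends by the continuity noted after \eqref{Mkato}. Suppose that $\Phi$ is elementary, with nonzero component $\beta$ and data $\rho',R',P,g$. Then
\[
\cR_\beta V_\beta\Phi_\beta=(\log R')^{-3}\,\Gamma_\beta(V_\beta\rho'1_P)\,g\,e^{-itH_0}.
\]
So (2) and (3) follow from Proposition \ref{p:log} and the boundedness of $\Omega$. For $\Phi^0$, we use $\Gamma_\beta(V_\beta)=I-W_\beta$ and Proposition \ref{p:two}.
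\end{proof}

\subsection{The interpolation algebras}
Let $\cO_0$ be the algebra of bounded, norm continuous functions $A(E)$, $E\ge0$, whose values are operators on $\cH$. Its norm is $\|A\|_{(0)}=\sup_E\|A(E)\|_{\cH\to\cH}$. It acts on fields, and $\|A\Phi\|_{(0)}\le\|A\|_{(0)}\|\Phi\|_{(0)}$. Let $\cO_1$ be the subalgebra on which
\[
\|A\|_{(1)}=\max\Big(\|A\|_{(0)},\ \sup_{\|\Phi\|_{(1)}\le1}\|A\Phi\|_{(1)}\Big)
\]
is finite. For $0<\theta<1$, we define $\cO_\theta$ by the norm
\begin{equation}\label{theta}
\|A\|_{(\theta)}=\inf\Big\{\sum_n\|A_n\|_{(0)}^{1-\theta}\|A_n\|_{(1)}^{\theta}\;:\;A=\sum_nA_n\Big\}.
\end{equation}
This norm dominates $\|\cdot\|_{(0)}$ and is submultiplicative. Absolutely convergent series converge in it, by concatenation of decompositions. Thus $\cO_\theta$ is a unital Banach algebra.

We need a scalar version as well. Let $\cW$ be the algebra of functions $\mu$ on $[0,\infty)$ such that $\mu(H_0)$ is convolution with an $L^1(X)$ function. We norm it by the $L^1$ norm of that function. Let $\cW_\theta$ be defined as in \eqref{theta}, from the supremum norm and the norm of $\cW$. The characters of $\cW$, which is the radial part of the Wiener algebra, are the evaluations at points of $[0,\infty)$. Since $\cW$ is dense in $\cW_\theta$, the same is true for $\cW_\theta$. Hence Wiener's lemma holds:
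\begin{equation}\label{wiener}
\mu\in\cW_\theta,\quad1+\mu\neq0\text{ on }[0,\infty)\quad\Longrightarrow\quad(1+\mu)^{-1}\in1+\cW_\theta .
\end{equation}

\begin{lemma}\label{l:scalar}
Let $a,b\in C_c^\infty(X)^3$ and $\phi\in C_c^\infty(\R)$, and let $\la b,\cdot\ra$ be the unweighted $L^2$ pairing.
\begin{enumerate}
\item We have $\|\mu I\|_{(1)}\le\|\mu\|_{\cW}$. In particular, $\cW_\theta\subset\cO_\theta$.
\item The function $\phi(E)\,a\la b,\cdot\ra$ belongs to $\cO_1$.
\item If $A\in\cO_\theta$, then $\phi(E)\la b,A(E)a\ra$ belongs to $\cW_\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $\mu\Phi=\Phi\mu(H_0)$, and $\mu(H_0)$ is an integral of translations.

For the other parts, consider the field
\[
\Phi_af(t)=a\cdot(\phi(H_0)e^{-itH_0}f)(0).
\]
Let $k_\phi\in\cS(X)$ be the convolution kernel of $\phi(H_0)$. It is even, so $(\phi(H_0)v)(0)=\int k_\phi(x+y)v(x+y)\,dy$ for every $x$. Therefore
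\[
\Phi_a=\int a\,k_\phi(\cdot+y)\,\tau_y\,e^{-itH_0}\,dy .
\]
Each component of $a\,k_\phi(\cdot+y)$ is $O(\la y\ra^{-7})$ times a bump of a fixed scale. Hence $\|\Phi_a\|_{(1)}<\infty$.

Let $\Phi$ be elementary, with nonzero component $\Phi_\beta=\chi\, g\,e^{-itH_0}$. Then
\[
\phi\,a\la b,\Phi\ra=\int\overline{b_\beta(y)}\,\chi(y)\,\Phi_a\tau_yg\,dy .
\]
As $|\chi|\le C$, this proves (2).

For (3), it suffices to show that $\mu=\phi\la b,Aa\ra$ satisfies $\|\mu\|_{\cW}\le C\|A\|_{(1)}$, the bound $\sup|\mu|\le C\|A\|_{(0)}$ being clear. Choose $\tilde\phi\in C_c^\infty(\R)$ with $\tilde\phi\phi=\phi$, and write $\tilde\phi(E)=\int\varkappa(t)e^{-itE}dt$. For a field $\Phi$, set
\[
\mathcal L_\Phi f=\int\varkappa(t)\la b,\Phi f(t)\ra\,dt .
\]
This is weakly continuous in $\Phi$. If $\Phi$ is elementary, then $|\mathcal L_\Phi f|\le C\|\tilde\phi(H_0)f\|_{L^\infty}\le C\|f\|_{L^\infty}$. So in general
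\[
|\mathcal L_\Phi f|\le C\|\Phi\|_{(1)}\|f\|_{L^\infty},\qquad f\in L^2\cap L^\infty .
\]
For $\Phi=A\Phi_a$, we have $\mathcal L_\Phi f=(\mu(H_0)f)(0)$. The kernel of $\mu(H_0)$ is an $L^2$ function, and we have shown that its $L^1$ norm is at most $C\|A\|_{(1)}$.
\end{proof}

\subsection{The inverse}
Fix $\chi_0\in C_c^\infty(\{|x|<1\})$ equal to $1$ for $|x|\le1/2$. Put $\chi_1=\chi_0(x/2)$, and $\chi_j=\chi_0(2^{-j}x)-\chi_0(2^{1-j}x)$ for $j\ge2$. Then $\sum_{j\ge1}\chi_j=1$, and $\chi_j$ is a fixed multiple of a bump of scale $2^j$. By Proposition \ref{p:decay} and Lemma \ref{l:fields},
\begin{equation}\label{pieces}
\|\chi_jK\|_{(0)}+\|\chi_jK\Phi^0\|_{(0)}\le C2^{-\delta j},\qquad\|\chi_jK\|_{(1)}+\|\chi_jK\Phi^0\|_{(1)}\le Cj^3 .
\end{equation}
In particular, $K\in\cO_\theta$ for every $0<\theta<1$.

\begin{proposition}\label{p:wiener}
For every $0<\theta<1$, we have $(I+K)^{-1}\in\cO_\theta$.
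\end{proposition}
\begin{proof}
We first approximate $K$ by a function of finite rank. Let $R=2^J$ and $\chi=\chi_0(x/R)$. Let $\phi(E)=\phi_0(E/E_0)$, where $\phi_0\in C_c^\infty(\R)$ equals $1$ on $[0,1]$. Let $\tilde\chi=\chi_0(x/2R)$. Finally, let $k_N\geq0$ be the product Fej\'er kernel of order $N$ and period $8R$, normalized to have integral $1$ over a period cube. We define, componentwise,
\[
\Pi_Nv=\tilde\chi\cdot\big(k_N*(\chi v)\big)=\int_{|y|\le3R}k_N(y)\,\tilde\chi\,\chi(\cdot-y)\,\tau_{-y}v\,dy .
\]
Since $k_N$ is a trigonometric polynomial, $\Pi_N$ is a finite sum $\sum_ia_i\la b_i,\cdot\ra$ with $a_i,b_i\in C_c^\infty(X)^3$. By Fej\'er's theorem, $\Pi_N\to\chi$ strongly on $\cH$. By the integral formula and Lemma \ref{l:fields}, $\|\Pi_NK\|_{(1)}\le C_J$ uniformly in $N$.

Now consider
\[
K_1:=K-\phi\,\Pi_NK=(1-\chi)K+(1-\phi)\chi K+\phi(\chi-\Pi_N)K .
\]
By \eqref{pieces}, the first term is small in $\cO_\theta$ if $J$ is large. Fix such a $J$. The norm $\|\phi\|_{\cW}$ does not depend on $E_0$, by scaling. So the second term is bounded in $\cO_1$ uniformly in $E_0$, while its $\cO_0$ norm is $O(E_0^{-\delta})$ by \eqref{decay}. It is therefore small in $\cO_\theta$ for large $E_0$. Fix such an $E_0$. The third term is bounded in $\cO_1$ uniformly in $N$. It tends to $0$ in $\cO_0$, because the operators $K(E)$ with $E\ge0$ in the support of $\phi$ form a compact set of compact operators.

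Thus we can arrange that $\|K_1\|_{(\theta)}<1$, and then $G=(I+K_1)^{-1}\in\cO_\theta$. Define a finite matrix $\mathsf m$ by
\[
\mathsf m_{ij}(E)=\phi(E)\la b_i,K(E)G(E)a_j\ra .
\]
Its entries belong to $\cW_\theta$ by Lemma \ref{l:scalar}(3). Since
\[
I+K=(I+K_1)\Big(I+\phi\sum_iGa_i\la b_i,K\,\cdot\ra\Big),
\]
Proposition \ref{p:inv} shows that $\det(1+\mathsf m(E))\ne0$ for all $E\ge0$. By \eqref{wiener} and Cramer's rule, the entries of $(1+\mathsf m)^{-1}$ belong to $\mathbb C+\cW_\theta$. Finally,
\[
(I+K)^{-1}=G-\sum_{i,j}[(1+\mathsf m)^{-1}]_{ij}\;G\,\big(\phi\,a_i\la b_j,\cdot\ra\big)\,KG,
\]
and every factor belongs to $\cO_\theta$ by Lemma \ref{l:scalar}.
\end{proof}

\section{Proof of Theorem \ref{T1}}
Let $1<p<\infty$, $p\neq2$, and put $\theta=|1-2/p|\in(0,1)$. By Proposition \ref{p:two} and \eqref{MLp}, each $W_\beta$ is bounded on $L^p$. It remains to estimate the last term of \eqref{formula}.

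By Proposition \ref{p:wiener}, we can write $(I+K)^{-1}=\sum_nA_n$ with $\sum_n\|A_n\|_{(0)}^{1-\theta}\|A_n\|_{(1)}^\theta<\infty$. Then
\[
\Omega(I+K)^{-1}K\Phi^0=\sum_{n,j}B_{n,j},\qquad B_{n,j}=\Omega A_n\chi_jK\Phi^0,
\]
with convergence in the operator norm of $L^2$. By \eqref{pieces} and Lemma \ref{l:fields}(3),
\[
\|B_{n,j}\|_{L^2\to L^2}\le C2^{-\delta j}\|A_n\|_{(0)},\qquad\|B_{n,j}\|_{\cM_2}\le Cj^3\|A_n\|_{(1)} .
\]
The second bound controls $B_{n,j}$ on $L^1$ and on $L^\infty$. By the Riesz--Thorin theorem,
\[
\|B_{n,j}\|_{L^p\to L^p}\le C\,2^{-\delta(1-\theta)j}j^{3\theta}\,\|A_n\|_{(0)}^{1-\theta}\|A_n\|_{(1)}^\theta .
\]
This is summable in $n$ and $j$. So $W_-$ is bounded on $L^p$ for all $1<p<\infty$. The statements for $W_+$ and for the adjoints follow by complex conjugation and duality.\qed

\section{Proof of Theorem \ref{T2}}\label{s:end}
If at most one potential is nonzero, then $W=W_\alpha\in\cM_1$ for some $\alpha$, and \eqref{MLp} applies. In this section, we will assume that $V_\beta$ and $V_\gamma$ are nonzero for two distinct pairs, and that $W$ is bounded on $L^p$ with $p=1$ or $p=\infty$. We will reach a contradiction by showing that the scattering amplitude is a measure, and that it is not.

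\subsection{Reduction to the scattering amplitude}
Let $f\in\cS(X)$, and let $\psi(t)=We^{-itH_0}f$ and $Q$ be as in the proof of Proposition \ref{p:formula}. Each term of $V\psi=\sum_\alpha T_\alpha Q_\alpha$ lies in $w_\alpha L^2(\R\times X)$. By \eqref{kato},
\[
\lim_{t\to+\infty}e^{itH_0}\psi(t)=Sf:=f-i\int_\R e^{isH_0}V\psi(s)\,ds\qquad\text{in }L^2 .
\]
Let $\cF$ be the unitary Fourier transform, and let $J_tv(x)=(2it)^{-3}e^{i|x|^2/4t}v(x/2t)$. Then $e^{-itH_0}=J_t\cF e^{i|x|^2/4t}$, and $J_t$ multiplies all $L^p$ norms by the same constant. Our assumption gives
\[
\|J_t^{-1}\psi(t)\|_{L^p}\le C\|\cF(e^{i|x|^2/4t}f)\|_{L^p}.
\]
As $t\to+\infty$, we have $J_t^{-1}\psi(t)\to\cF Sf$ in $L^2$, and the right side tends to $C\|\cF f\|_{L^p}$. By Fatou's lemma, $\cF S\cF^{-1}$ is bounded on $L^p$. Since $p=1$ or $p=\infty$, the mollifications of its Schwartz kernel are bounded in $L^1_{\rm loc}$. So this kernel is a Radon measure on $X\times X$.

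Let $Z(E)$ be the restriction of $\cF f$ to the sphere $|\xi|^2=E$, normalized so that $f\mapsto(Z(E)f)_{E>0}$ is unitary onto $L^2(dE;L^2(\Sp^5))$. By Lemma \ref{l:unif}, the operators $Z(E)w_\alpha$ are uniformly bounded. The Fourier transform in $t$ of $e^{-itH_0}f$ is $2\pi Z^*Zf$. Hence $S$ acts at energy $E$ as $I-2\pi i\,Z\cT Z^*$, where
\begin{equation}\label{Texp}
\cT=\sum_\alpha T_\alpha-\sum_{\gamma'\neq\beta'}T_{\gamma'}R_0T_{\beta'}+\cT',\qquad\cT'v=\sum_\alpha T_\alpha\big[(I+K)^{-1}K^2(v,v,v)\big]_\alpha .
\end{equation}
We regard the kernel of $Z\cT Z^*$, which is the scattering amplitude, as a distribution on
\[
Y=\{(\xi,\eta)\in X\times X:|\xi|^2=|\eta|^2=E>0\}.
\]
We have shown that it is a Radon measure on $Y$.

\subsection{Three or more collisions}
\begin{lemma}\label{l:rem}
The kernel of $Z\cT'Z^*$ belongs to $H^{-1/3}_{\rm loc}(Y)$.
\end{lemma}
\begin{proof}
Let $\mathfrak S_q$ denote the Schatten classes, and let $E$ stay in a compact subset of $(0,\infty)$. For $\alpha\neq\alpha'$, since $(x^\alpha,x^{\alpha'})$ are coordinates on $X$,
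\[
\|w_\alpha\,n(D)\,w_{\alpha'}\|_{\mathfrak S_2}=C\|n\|_{L^2(X)} .
\]
Using the functions $m_T$ from the proof of Proposition \ref{p:decay}, write
\[
R_0(E)=m_1(H_0-E)+\sum_{j\ge0}(m_{2^{j+1}}-m_{2^j})(H_0-E).
\]
Between $w_\alpha$ and $w_{\alpha'}$, the $j$th term of the sum has operator norm $O(2^{-j/2})$ by \eqref{IO}. Its $\mathfrak S_2$ norm is $O(2^{j/2})$, because $m_{2^{j+1}}-m_{2^j}=2^jn(2^j\,\cdot)$ for a fixed Schwartz function $n$. Its $\mathfrak S_{9/2}$ norm is therefore $O(2^{-j/18})$. The part of the first term with $\la\xi\ra\sim2^j$ has operator norm $O(2^{-2j})$ and $\mathfrak S_2$ norm $O(2^j)$, hence $\mathfrak S_{9/2}$ norm $O(2^{-2j/3})$.

It follows that $K(E)\in\mathfrak S_{9/2}$ and $Z\cT'Z^*\in\mathfrak S_{9/4}$, locally uniformly in $E$. By Weyl's law, $(1-\Delta_{\Sp^5})^{-1/6}\in\mathfrak S_{18}$. As $4/9+1/18=1/2$, the operator $(1-\Delta_{\Sp^5})^{-1/6}Z\cT'Z^*$ is Hilbert--Schmidt, locally uniformly in $E$.
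\end{proof}

\subsection{Two collisions}
The kernel of $ZT_\alpha Z^*$ is supported in $\{\xi_\alpha=\eta_\alpha\}$. To describe the second sum in \eqref{Texp}, set
\[
t_\alpha(a,b;k)=\la e_a,(V_\alpha-V_\alpha r_\alpha(k)V_\alpha)e_b\ra_{L^2(X^\alpha)} .
\]
This is a $C^2$ function by \eqref{JK}. For $\gamma'\ne\beta'$, let $\zeta'$ be the unique vector with $\zeta'_{\gamma'}=\xi_{\gamma'}$ and $\zeta'_{\beta'}=\eta_{\beta'}$, and put $\Lambda_{\gamma'\beta'}=|\zeta'|^2-E$. We compute the kernel of $ZT_{\gamma'}R_0(E+i\epsilon)T_{\beta'}Z^*$ in momentum space, using that $T_\alpha$ conserves the momentum in $X_\alpha$. Up to a smooth positive factor, it equals
\begin{equation}\label{double}
\frac{t_{\gamma'}(\xi^{\gamma'},\zeta'^{\gamma'};|\xi^{\gamma'}|)\;t_{\beta'}(\zeta'^{\beta'},\eta^{\beta'};|\eta^{\beta'}|)}{\Lambda_{\gamma'\beta'}-i\epsilon}.
\end{equation}

\begin{lemma}\label{l:point}
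There is a point of $Y$ at which the following hold:
\begin{enumerate}
\item $\Lambda_{\gamma\beta}=0$, $d\Lambda_{\gamma\beta}\ne0$, and the numerator of \eqref{double} for $(\gamma,\beta)$ is nonzero;
\item $\xi_\alpha\ne\eta_\alpha$, $\xi^\alpha\ne0$ and $\eta^\alpha\ne0$ for all $\alpha$;
\item $\Lambda_{\gamma'\beta'}\ne0$ for all $(\gamma',\beta')\ne(\gamma,\beta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal N$ be the connected real analytic manifold of all $(\zeta,\omega,\omega')\in X\times\Sp^2\times\Sp^2$ with $\zeta^\beta\neq0$ and $\zeta^\gamma\neq0$. Map it to $Y$ by
\[
\eta_\beta=\zeta_\beta,\quad\eta^\beta=|\zeta^\beta|\omega,\qquad\xi_\gamma=\zeta_\gamma,\quad\xi^\gamma=|\zeta^\gamma|\omega' .
\]
Then $\Lambda_{\gamma\beta}=0$ on the image. For fixed $\eta$, the variable $\xi_\gamma$ can be varied freely on $Y$, and $\xi_\gamma\mapsto\zeta^\beta$ is an affine isomorphism. Since $\Lambda_{\gamma\beta}=|\zeta^\beta|^2-|\eta^\beta|^2$, its differential does not vanish on the image.

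On $\mathcal N$, the numerator is a product of two on-shell amplitudes, in the independent variables $(\zeta^\beta,\omega)$ and $(\zeta^\gamma,\omega')$. Neither vanishes identically. Indeed, by \eqref{JK}, $t_\alpha(a,b;k)$ tends to a multiple of $\hat V_\alpha(a-b)$ when $|a|=|b|=k\to\infty$ with $a-b$ fixed. So (1) holds on a nonempty open subset of $\mathcal N$.

Each condition in (2) and (3) says that some real analytic function on $\mathcal N$ is nonzero. It suffices to check that none of these functions vanishes identically. For $\alpha\neq\beta$, the vector $\eta_\alpha$ varies with $\omega$ while $\xi$ does not. Likewise, $\xi_\beta$ varies with $\omega'$ while $\eta$ does not. Also, $\xi=\eta=\zeta$ for suitable $\omega,\omega'$. This settles (2).

For (3), by symmetry between $(\xi,\gamma)$ and $(\eta,\beta)$, we may assume $\beta'\ne\beta$. By \eqref{jacobi}, there are nonzero constants $c,s,c',s'$ with
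\[
\eta_{\beta'}=c\zeta_\beta+s|\zeta^\beta|\omega,\qquad s'^2|\zeta'|^2=|\xi_{\gamma'}|^2+|\eta_{\beta'}|^2-2c'\xi_{\gamma'}\cdot\eta_{\beta'} .
\]
So $\Lambda_{\gamma'\beta'}$ is affine in $\omega$, with linear part a nonzero multiple of $\omega\cdot(c\zeta_\beta-c'\xi_{\gamma'})$. If $\Lambda_{\gamma'\beta'}$ vanished identically, we would have $c\zeta_\beta=c'\xi_{\gamma'}$ on $\mathcal N$. This is impossible. If $\gamma'\neq\gamma$, then $\xi_{\gamma'}$ varies with $\omega'$. If $\gamma'=\gamma$, then $\xi_{\gamma'}=\zeta_\gamma$ is independent of $\zeta_\beta$.
\end{proof}

\subsection{Conclusion}
Write $\Lambda=\Lambda_{\gamma\beta}$. By \eqref{Texp}, \eqref{double} and Lemma \ref{l:rem}, near the point given by Lemma \ref{l:point} the amplitude equals
\[
\frac{a}{\Lambda-i0}\qquad\text{modulo }H^{-1/3}_{\rm loc}(Y),
\]
where $a$ is $C^1$ and nonzero. Multiply by a nonnegative cut-off with sufficiently small support, equal to $1$ near the point, and push forward by the submersion $\Lambda$. Since the amplitude is a Radon measure, we obtain a finite measure $\mu$ on $\R$ of the form
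\[
\mu=\frac{a_0}{\Lambda-i0}+v,\qquad a_0\neq0,\quad v\in H^{-1/3}(\R).
\]

Let $\hat\mu(t)=\int e^{it\Lambda}d\mu$. The transform of $(\Lambda-i0)^{-1}$ is $2\pi i\,1_{\{t>0\}}$, and $\int_{-T}^T|\hat v|\,dt=O(T^{5/6})$ by the Cauchy--Schwarz inequality. Hence, as $T\to\infty$,
\[
\frac1T\int_0^T\hat\mu\,dt\to2\pi i\,a_0,\qquad\frac1T\int_{-T}^0\hat\mu\,dt\to0 .
\]
For a finite measure, however, both averages tend to $\mu(\{0\})$ by dominated convergence. This contradiction proves Theorem \ref{T2} for $W_-$, and the case of $W_+$ follows by complex conjugation.\qed

\end{document}
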